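# Simple spectrum for Hecke operators in prime power level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $T_2$ has no repeated eigenvalue on $S_k(3^n,\chi)$, for every weight $k\ge2$, every $n\ge 2$ and every primitive character $\chi$. The same holds for $T_\ell$ whenever $\ell\equiv 2,5 \pmod 9$, and we compute the exact $3$-adic distance between two eigenvalues. For any odd prime $p$, and $\ell$ subject to a congruence condition modulo $p^2$, we show that the number of distinct eigenvalues of $T_\ell$ on $S_k(\Gamma_0(p^r))$ has the order of magnitude of the dimension. Finally, we exhibit Ramanujan graphs of degree $6$ whose number of distinct eigenvalues is proportional to the number of vertices.

## 1. Introduction

Fix a prime $\ell$, and let $T_\ell$ act on cusp forms of weight $k$ and level $N$ prime to $\ell$. How large can the multiplicity of an eigenvalue be when $N$ grows? The conjectures of Maeda type (see [CG]) suggest that newforms should rarely share an eigenvalue, unless a twist or complex multiplication forces it.

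Much less has been proved. Serre's equidistribution theorem [Se97] bounds the multiplicities by $o(D)$, where $D$ is the dimension. Murty and Sinha [MS] obtained $O(D\log \ell/\log kN)$, which guarantees about $\log kN$ distinct eigenvalues. Later work treats several operators at once [SZ] and Atkin–Lehner subspaces [KMRX]. The particular eigenvalue $0$ is understood when the level is fixed and the weight varies [Sa], [CS]. As far as we know, no sequence of spaces of unbounded dimension was known on which a fixed $T_\ell$ has simple spectrum, or even a positive proportion of distinct eigenvalues.

In this paper we give such sequences. Instead of equidistribution we use congruences: we show that two eigenvalues differ by finding the exact power of $p$ dividing their difference. The proof has two parts.

1) *A chain.* Two newforms of $p$-power level, with the same weight and character and suitably related slopes, can be joined by alternately conjugating the form and changing its weight in a $p$-adic family. Conjugation preserves a normalized eigenvalue, and each change of weight alters it by a known amount. These amounts add up instead of cancelling.

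2) *A base case.* The chain cannot separate families whose indices differ modulo $p$. For $p=3$ we separate them by computing one trace in level $27$.

The tools have appeared before with other aims. Conjugation as a step in a chain of congruences is used by Dieulefait [Di]. Alternating $p$-adic families with twin forms is the mechanism of the infinite fern [GM], and Newton and Thorne [NT] use it on the Buzzard–Kilford annuli [BK] to propagate automorphy. In [LWX] and [BP] the same involution gives the periodicity of slopes. Our main external input is the description of the eigencurve near the boundary of weight space [LWX], [DY].

Here are the results. We fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\mathbb C_p$, and normalize the valuation by $v(p)=1$. The *slope* of an eigenform is $v(a_p)$. In section 5 we prove:

**Theorem 1.1.** *Let $p=3$ and let $\ell\equiv 2,5\pmod 9$ be prime. Let $k\ge2$, $m\ge1$, and let $\chi$ have conductor $3^{m+1}$, with $\chi(-1)=(-1)^k$. Then $T_\ell$ has no repeated eigenvalue on $S_k(3^{m+1},\chi)$.*

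*More precisely, this space has a basis of newforms $f_j$ of slope $j/3^{m-1}$, for $0<j<(k-1)3^{m-1}$. If $j\ne j'$ and $\nu=v(j-j')$, then*
$$
v\big((-1)^ja_\ell(f_j)-(-1)^{j'}a_\ell(f_{j'})\big)=
\begin{cases}3^{\nu+1-m}&\text{if }\nu+1<m,\\ \nu+2-m&\text{if }\nu+1\ge m.\end{cases}
$$

The next statement concerns trivial character. It covers asymptotically half of the newforms of level $3^{2n}$.

**Theorem 1.2.** *Let $\ell$ be as above. Consider the newforms of weight $k$, trivial character and level any power of $3$ whose local component at $3$ is a wildly ramified principal series. No two of them have the same $a_\ell$. For each of them, $a_\ell$ generates the coefficient field, and if $k=2$ the attached abelian variety has simple reduction over $\mathbb F_\ell$.*

For the other primes we obtain the correct order of magnitude.

**Theorem 1.3.** *Let $p$ be an odd prime, and let $\ell\neq p$ be a prime with $\ell\not\equiv1 \pmod p$ and $\ell^{p-1}\not\equiv 1\pmod{p^2}$. There are $c>0$ and $r_0$, depending only on $p$, with the following property. Let $k\ge 2$, $r\ge r_0$, and let $V$ be $S_k(\Gamma_0(p^r))$, or $S_k(p^r,\chi)$ with $\chi$ primitive. Then $T_\ell$ has at least $c\dim V$ distinct eigenvalues on $V$.*

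In particular, at least $\frac c2\dim V$ eigenvalues have multiplicity at most $2/c$. For $\ell=2$ the theorem applies to every odd prime that is not a Wieferich prime.

In section 6 we prove:

**Theorem 1.4.** *Let $G_r$ be the $6$-regular Ramanujan graph on $\mathbb P^1(\mathbb Z/7^r)$ defined by the quaternions $1\pm2i,\ 1\pm2j,\ 1\pm2k$. It has at least $c\,|G_r|$ distinct eigenvalues, for an absolute constant $c>0$.*

**Notation.** Throughout, $p$ is odd, $u=1+p$, and $\omega$ is the Teichmüller character. We write
$$
\ell=\omega(\ell)u^\lambda\quad(\lambda\in\mathbb Z_p),\qquad N_m=p^{m-1},\qquad e_m=(p-1)p^{m-1}.
$$
A weight is a continuous even character $\kappa$ of $\mathbb Z_p^\times$. It lies on *disc $d$* if it agrees with $\omega^d$ on roots of unity. On each disc we use the coordinates $x=\kappa(u)/u$ and $T=x-1$, and $\mathcal A$ denotes the annulus $0<v(T)<1$.

A character $\chi$ of conductor $p^{m+1}$, $m\ge1$, is given by $\zeta=\chi(u)$, of order $p^m$, and by its *tame exponent* $t$, such that $\chi=\omega^t$ on roots of unity. Forms of weight $k$ and character $\chi$ have $p$-adic weight $z^k\chi(z)$. This is the point $x=\zeta u^{k-1}$ of disc $k+t$, where $v(T)=1/e_m$.

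**Definitions.** We work in tame level $\Gamma_0(M)$, with a fixed system $(\bar a_q)_{q\nmid Mp}$ of eigenvalues in $\mathbb F_p$. There are two cases.

* *The Eisenstein case:* $M=1$, $\bar a_q=1+q$, and $\ell$ is as in Theorem 1.3. For $p=3$ this means $\ell\equiv2,5\pmod 9$.
* *The cuspidal case,* needed only for Theorem 1.4: $M=2$, $p=7$, $\ell=5$, and $\bar a_q$ comes from the newform of weight $2$ and level $14$.

An eigenform has *type $a$* if $a_q\equiv q^a\bar a_q$ for all primes $q\nmid Mp$. Its weight then lies on disc $2+2a$, as one sees from the determinant of the residual Galois representation.

## 2. Separating the eigenvalues: an outline

The argument common to all four theorems has five steps.

1) Count the ordinary forms of types $0$ and $-1$.

2) Deduce that two infinite sequences of pieces of the eigencurve have degree one over $\mathcal A$.

3) Normalize the eigenvalue of $T_\ell$ on these pieces. This gives functions $A_j$ on $\mathcal A$, for $j\in\mathbb Z$, with a strong integrality property.

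4) Run the chain. It gives the exact valuation of $A_j-A_{j'}$ at classical weights of conductor $p^{m+1}$, provided that $N_m$ divides $j-j'$.

5) Compare two consecutive conductors to find the order at $T=0$ of $A_j-A_{j'}$ modulo $p$. This determines the valuation at all larger conductors.

Step 4 alone says nothing in weight $2$, where all indices of classical forms are smaller than $N_m$. Step 5 is what reaches that case: it turns information in small level and large weight into information in large level and any weight.

## 3. The five steps

We use the following known facts. Write $M_\kappa^\dagger$ for the overconvergent forms of weight $\kappa$ and tame level $\Gamma_0(M)$.

**(F1) The eigencurve** ([CM], [Bu]). The finite slope eigensystems in the spaces $M_\kappa^\dagger$ are the points of a rigid curve over $\mathbb Q_p$, finite over the spectral curve of $U_p$. The $a_q$ are analytic functions on it, bounded by $1$, and the residual eigensystem is locally constant.

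**(F2) Classicality** ([Co], [Ka]). Let $\kappa=z^k\chi$, with $\chi$ of conductor $p^{m+1}$. Then $M_k(Mp^{m+1},\chi)$ embeds in $M^\dagger_\kappa$ and contains its part of slope less than $k-1$.

**(F3) The halo.** Over $\mathcal A$, the eigencurve is a disjoint union of pieces $X_I$, each finite over $\mathcal A$. Here $I$ runs over the points $\{j\}$ and the open intervals $(j,j+1)$, for integers $j\ge0$, and on $X_I$ the slope lies in $(p-1)v(T)\cdot I$. This is [LWX, Theorem 1.3] for definite quaternion algebras, extended to $\mathrm{GL}_2$ in [DY]. For $p=3$ and $M=1$ the decomposition into annuli is due to Roe [Ro].

By Riesz theory, (F1) and (F3) show that the part of $M_\kappa^\dagger$ of type $a$ with slope in $(p-1)v(T)\cdot I$ is the fibre of a vector bundle on $\mathcal A$. This bundle and its Hecke action are defined over $\mathbb Q_p$. For $I=\{j\}$ we call its rank $d(j,a)$.

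**(F4) Twins.** Let $f\in S_k(Mp^{m+1},\chi)$ be a normalized eigenform, with $\chi$ of conductor $p^{m+1}$. Conjugating its coefficients gives an eigenform $f^*$ of character $\chi^{-1}$ with
$$
a_q(f^*)=\chi(q)^{-1}a_q(f)\quad (q\nmid Mp),\qquad a_p(f^*)=p^{k-1}/a_p(f).
$$
So if $f$ has slope $h$ and type $a$, then $f^*$ has slope $k-1-h$ and type $a-t$, where $t$ is the tame exponent of $\chi$. The same formulas hold when $M=1$, $f$ is the Eisenstein series with $a_q=1+\chi(q)q^{k-1}$, and $f^*$ is the one with $a_q=\chi(q)^{-1}+q^{k-1}$. We call $f^*$ the *twin* of $f$.

### 3.1. Step 1

**Lemma 3.1.** *Let $\chi$ be even of conductor $p^2$. Then $S_2(Mp^2,\chi)$ contains no ordinary form of type $-1$. If $\chi$ has tame exponent $0$, its ordinary part of type $0$ has dimension $0$ in the Eisenstein case and $1$ in the cuspidal case. In both cases $d(0,0)=1$.*

*Proof.* For $p=3$ we have $S_2(9,\chi)=0$. For $p\ge5$, Hida theory [Hi] lets us count ordinary cusp forms in level $M$ instead: in weight $p+1$ for type $0$, and in weight $p-1$ for type $-1$.

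In the Eisenstein case, suppose that $f$ is such an eigenform, of weight $k=p\pm1$. Its residual representation is $1\oplus\omega^{k-1}$. The second character is ramified, so $a_p\equiv1$ and $f\equiv\sum_{n\ge1}\sigma_{k-1}(n)q^n$. We exclude this as in [Se73].

* If $k=p+1$, then $E_{p+1}+24f\equiv1$. This is impossible because $p-1\nmid p+1$.
* If $k=p-1$, then $f-f^p\equiv-\frac1{24}\theta^{p-2}E_{p+1}$. The left side has filtration at most $p(p-1)$, and the right side has filtration $p^2-1$.

Thus in the Eisenstein case the ordinary Eisenstein series is the only contribution to $d(0,0)$.

In the cuspidal case $S_6(\Gamma_0(2))=0$ and $\dim S_8(\Gamma_0(2))=1$, while the newform of level $14$ is ordinary at $7$. This gives the stated counts. Moreover $\bar a_3=-2$ is not of the form $3^b+3^{1-b}$ in $\mathbb F_7$, so no Eisenstein series has any of our types. ∎

### 3.2. Step 2

**Lemma 3.2.** *For all $j\ge1$ we have $d(j,j)=d(j,j-1)=1$.*

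*Proof.* We use characters of conductor $p^2$, for which $(p-1)v(T)=1$. In weight $j+2$, the forms of slope $j$ or $1$ are classical and cuspidal by (F2). Type $a$ corresponds to tame exponent $2a-j$. Taking twins therefore gives $d(j,a)=d(1,j-a)$. In particular $d(1,0)=d(1,1)$, and it suffices to show that $d(1,1)=1$.

Let $h_k(\chi,a)$ be the dimension of the type $a$ part of
$$
H^1\big(\Gamma_0(Mp^2),\mathrm{Sym}^{k-2}\otimes\chi\big)
$$
in characteristic zero. By Eichler–Shimura, it counts cusp forms twice and Eisenstein series once. There is no $H^0$ in characteristic zero. The group has no $p$-torsion, so it has no cohomology above degree $1$, even modulo $p$. Hence $-h_k(\chi,a)$ is an Euler characteristic, which can be computed modulo $p$ and is additive in the coefficients.

Modulo $p$ all the matrices involved are triangular. So $\mathrm{Sym}^1\otimes\chi$ has two constituents: the character $\chi\omega$, and the character $\chi\omega^{-1}$ twisted by the determinant. That twist multiplies $T_q$ by $q$. Taking $\chi$ of tame exponent $1$, we get
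$$
h_3(\chi,1)=h_2(\chi\omega,1)+h_2(\chi\omega^{-1},0).\tag{1}
$$

Let $n$ and $n'$ be the dimensions of the cuspidal parts of slope in $[0,1)$ and of types $1$ and $0$, respectively. By (F2) and (F3) they are the same in weights $2$ and $3$. The cusp forms in (1) are counted as follows.

* $S_3(\chi)$, type $1$: there are $n$ of slope less than $1$, $d(1,1)$ of slope $1$, and, by taking twins, $n'$ of slope greater than $1$.
* $S_2(\chi\omega)$, type $1$: there are $n$ of slope less than $1$. There are none of slope $1$, since their twins would be ordinary of type $-1$.
* $S_2(\chi\omega^{-1})$, type $0$: there are $n'$ of positive slope, by taking twins, and $o$ ordinary ones, where $o$ is given by Lemma 3.1.

In the cuspidal case $o=1$ and no Eisenstein series contribute. In the Eisenstein case $o=0$, and each space has two Eisenstein series. For both of the first two spaces these reduce to $1\oplus\omega^3$ and $\omega\oplus\omega^2$, so their contributions cancel. For the third, both have type $0$. In either case (1) becomes
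$$
2\big(n+d(1,1)+n'\big)=2n+2n'+2 .\qquad ∎
$$

### 3.3. Step 3

By the last two lemmas, $T_\ell$ acts on the bundles just counted through analytic functions on $\mathcal A$, defined over $\mathbb Q_p$. Write $b_j(x)$ for the function attached to $I=\{j\}$ and type $j$, for $j\ge0$. Write $b_j^*(x)$ for the one attached to $I=\{j\}$ and type $j-1$, for $j\ge1$. Define
$$
A_j(x)=\omega(\ell)^{-j}x^{-\lambda/2}\,b_j(x)\quad(j\ge0),\qquad
A_{-j}(x)=\omega(\ell)^{1-j}x^{\lambda/2}\,b_j^*(x^{-1})\quad(j\ge1).
$$

Let $R$ be the ring of analytic functions on $\mathcal A$, defined over $\mathbb Q_p$ and bounded by $1$:
$$
R=\Big\{\sum_{n\in\mathbb Z}c_nT^n:\ c_n\in\mathbb Z_p,\ v(c_n)\ge-n\Big\}.
$$
Reducing coefficients modulo $p$ gives a ring homomorphism $R\to\mathbb F_p[[T]]$, written $F\mapsto\bar F$. The ideal $TR$ contains $p$, and it is defined by $v(c_n)\ge1-n$ for $n\le0$. Put $R_0=\mathbb Z_p+TR$. This subring contains $\mathbb Z_p[[T]]$ and is stable under $x\mapsto x^{-1}$.

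**Lemma 3.3.** *Every $A_j$ lies in $R_0$. The coefficient of $T$ in $A_0$ is a unit.*

*Proof.* Let $b$ be $b_j$ or $b^*_j$, and let $c\in\mathbb Z_p$ lift the residual eigenvalue of $T_\ell$. The points of the eigencurve of the relevant type with $v(T)\ge\frac12$ and slope at most $j(p-1)$ form an affinoid. On it $|a_\ell-c|<1$ at every point, so $|a_\ell-c|\le\rho$ for some $\rho<1$, by the maximum principle.

Hence $|b-c|\le\rho$ for $\frac12\le v(T)<1$. Let $v(T)$ tend to $1$. The Laurent coefficients of $b-c$ then satisfy $v(c_n)+n>0$, so $b-c\in TR$. This proves the first claim.

In the Eisenstein case $b_0=1+\omega(\ell)x^\lambda$, so
$$
A_0=x^{-\lambda/2}+\omega(\ell)x^{\lambda/2}.
$$
The coefficient of $T$ is $(\omega(\ell)-1)\lambda/2$, which is a unit by the two hypotheses on $\ell$.

In the cuspidal case $b_0\in\mathbb Z_7[[T]]$ is the fifth coefficient of the Hida family through
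$$
\eta(z)\eta(2z)\eta(7z)\eta(14z)=q-q^2-2q^3+q^4+0\cdot q^5+\cdots,
$$
$$
\eta(z)^8\eta(2z)^8=q-8q^2+12q^3+64q^4-210q^5+\cdots.
$$
So $b_0(u)=0$ and $b_0(u^7)=-210$. Since $v(210)=v(u^7-u)=1$, the function $b_0$ is $x-u$ times a unit, and so is $A_0$. ∎

**Lemma 3.4.** *Let $F=\sum c_nT^n\in R_0$ and $x\in\mathcal A$.*

*(i) Let $d\le\infty$ be the order of $\bar F$ at $T=0$. Then $\min(v(F(x)),1)=\min(d\,v(x-1),1)$.*

*(ii) If $v(y-1)=v(x-1)$, then $F(y)-F(x)=(y-x)(c_1+\varepsilon)$ with $|\varepsilon|<1$.*

*(iii) Suppose that $F\in TR$, that $F(x)=0$, and that $x-1$ is a root of a monic Eisenstein polynomial $P\in\mathbb Z_p[T]$. Then $F\in PR$.*

*Proof.* For $n<0$ the term $c_nT^n$ has valuation greater than $1$ on $\mathcal A$. This gives (i).

The difference quotient of $c_nT^n$ between $x$ and $y$ has absolute value at most $|c_n|\,|x-1|^{n-1}$. This is less than $1$ both for $n\ge2$ and for $n<0$, which gives (ii).

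In (iii), $F$ vanishes at every root of $P$, so $F/P$ is analytic on $\mathcal A$. On the circle $|T|=\rho$ its Gauss norm is at most $\rho/\max(\rho^{\deg P},1/p)$. This bound tends to $1$ as $\rho\to1$ and as $\rho\to1/p$. Hence the Laurent coefficients of $F/P$ satisfy the conditions defining $R$. ∎

### 3.4. Step 4

Let $\zeta$ have order $p^m$, let $s\ge1$ be an integer, and let $0\le j<sN_m$. At $x=\zeta u^s$, the eigenform defining $b_j(x)$ has weight $s+1$ and slope $j/N_m<s$. It is therefore classical, and it is cuspidal if $j>0$. Call it $f(\zeta,s,j)$. Its character $\chi$ has $\chi(u)=\zeta$ and tame exponent $t\equiv2j+1-s \pmod{p-1}$.

Put $i=sN_m-j\ge1$. The twin of $f(\zeta,s,j)$ lies over $\zeta^{-1}u^s$. It has slope $i/N_m$ and type $j-t\equiv i-1\pmod{p-1}$. Thus
$$
b_i^*(\zeta^{-1}u^s)=\omega(\ell)^{-t}\zeta^{-\lambda}\,b_j(\zeta u^s).
$$
With our normalization this becomes
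$$
A_j(\zeta u^s)=A_{j-sN_m}(\zeta u^{-s})\qquad(0\le j<sN_m).\tag{2}
$$

Since $u\equiv1\pmod p$, Lemma 3.4(ii) and (2) give $A_j(\zeta)\equiv A_{j-sN_m}(\zeta)\pmod p$. By Lemma 3.4(i),
$$
\bar A_j\equiv\bar A_{j-sN_m}\pmod{T^{e_m}}.\tag{3}
$$
For $m=1$ this links every nonnegative index to every negative one. As $e_1\ge2$, we obtain
$$
\bar A_j\equiv\bar A_0\pmod{T^2}\qquad\text{for all }j\in\mathbb Z.\tag{4}
$$
In particular $A_j-A_{j'}\in TR$, and the coefficients of $T$ in all the $A_j$ are congruent to one unit $\gamma$.

**Proposition 3.5.** *Let $0\le j<sN_m$ and $j'=j+KN_m$, with $K\ge1$. Then*
$$
v\big(A_{j'}(\zeta u^s)-A_j(\zeta u^s)\big)=1+v(K).
$$

*Proof.* Put $n=j-sN_m=j'-(s+K)N_m$. The chain is
$$
A_j(\zeta u^s)=A_n(\zeta u^{-s})\ \rightsquigarrow\ A_n(\zeta u^{-s-K})=A_{j'}(\zeta u^{s+K})\ \rightsquigarrow\ A_{j'}(\zeta u^s).
$$
The equalities are instances of (2), and the arrows are changes of weight. By Lemma 3.4(ii), the two arrows add
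$$
\zeta u^{-s-K}(1-u^K)(\gamma+\varepsilon_1)\qquad\text{and}\qquad \zeta u^{s}(1-u^K)(\gamma+\varepsilon_2),
$$
with $|\varepsilon_1|,|\varepsilon_2|<1$. The total is $(1-u^K)(2\gamma+\varepsilon)$ with $|\varepsilon|<1$. Since $p$ is odd, its valuation is $v(1-u^K)=1+v(K)$. ∎

### 3.5. Step 5

**Proposition 3.6.** *Let $0\le j<j'$, and suppose that $\nu=v(j'-j)\ge1$. Then $\bar A_{j'}-\bar A_j$ has order exactly $e_{\nu+1}$.*

*Proof.* Put $\Delta=A_{j'}-A_j\in TR$ and choose $s>j$. Let $\xi=\zeta u^s$ and $\xi'=\zeta' u^s$, where $\zeta$ has order $p^{\nu+1}$ and $\zeta'$ has order $p^\nu$. Proposition 3.5 gives
$$
v(\Delta(\xi))=1,\qquad v(\Delta(\xi'))=2.
$$

The minimal polynomial $P$ of $\xi-1$ is Eisenstein of degree $e_{\nu+1}$. The element $\Delta(\xi)/p$ is a unit of $\mathbb Z_p[\xi]=\mathbb Z_p[T]/(P)$. Lift it to $G\in\mathbb Z_p[T]$, which then has unit constant term. By Lemma 3.4(iii),
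$$
\Delta=pG+PH,\qquad H\in R.
$$

Now evaluate at $\xi'$. There $\Delta$ has valuation $2$ and $pG$ has valuation $1$, so $PH$ has valuation $1$. The polynomial $P$ itself has valuation $1$ at this point: its leading term has valuation $p$, so its constant term dominates. Hence $H(\xi')$ is a unit.

All nonconstant terms of an element of $R$ have positive valuation on $\mathcal A$. So the constant term of $H$ is a unit, and $\bar\Delta=T^{e_{\nu+1}}\bar H$ has the stated order. ∎

## 4. The base case for $p=3$

The last proof fails for $\nu=0$, because $\xi'$ is then outside $\mathcal A$. For $p=3$ the trace formula replaces it. We use the dimension formula [CSt]
$$
\dim S_k(3^{m+1},\chi)=(k-1)3^{m-1}-1\qquad(\chi\text{ primitive},\ \chi(-1)=(-1)^k,\ m\ge1,\ k\geq 2).
$$
The forms $f(\chi(u),k-1,j)$ with $0<j<(k-1)3^{m-1}$ have distinct slopes, so they are a basis of this space.

For $p=3$ there is only one disc, and all types coincide, so $b_j^*=b_j$. As $\omega(\ell)=-1$, we get
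$$
A_{-j}(x)=-A_j(x^{-1})\qquad(j\ge0).\tag{5}
$$
For $j=0$ this follows from the explicit formula for $A_0$.

**Proposition 4.1.** *For $p=3$, Proposition 3.6 also holds when $\nu=0$.*

*Proof.* By (4) we may write $\bar A_j\equiv\bar A_0+\epsilon_jT^2\pmod{T^3}$. By Proposition 3.6, $\epsilon_j$ depends only on $j$ modulo $3$ for $j\ge0$. We must show that $\epsilon_0=0$, $\epsilon_1$ and $\epsilon_2$ are distinct.

From (3), with $m=2$, $s=1$ and $j=2$, we get $\epsilon_2=\epsilon_{-1}$. From (5) we get $\epsilon_{-1}=-\epsilon_1$. So it suffices to prove that $\epsilon_1\ne\epsilon_2$.

For $\chi$ even of conductor $27$, the trace of $T_\ell$ on $S_2(27,\chi)$ is $x^{\lambda/2}(A_2-A_1)(x)$, at a point with $v(x-1)=1/6$. By Lemma 3.4(i), we need this trace to have valuation $1/3$.

Let $\chi$ be an even character modulo $3^n$, trivial if $n=1$ and primitive if $n\ge2$. Since $\ell\equiv2\pmod 3$, the discriminant $w^2-4\ell$ is prime to $3$ for every integer $w$, and it is a square modulo $3$ exactly when $3\mid w$. The Eichler–Selberg formula [CSt] therefore reads
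$$
\operatorname{Tr}\big(T_\ell\mid S_2(3^n,\chi)\big)=-\frac12\sum_{\substack{w^2<4\ell\\ 3\mid w}}H(4\ell-w^2)\big(\chi(z_w)+\chi(z_w')\big)-1-\chi(\ell)+\delta_{n,1}(\ell+1).
$$
Here $z_w,z'_w\in\mathbb Z_3^\times$ are the roots of $X^2-wX+\ell$, and $H$ is the Hurwitz class number, which is $3$-integral at these arguments.

Apart from its last term, the right side is the value at $\chi(u)-1$ of a series $F\in\mathbb Z_3[[X]]$ that does not depend on $n$. The space is zero for $n=1$, so $F(0)=-(\ell+1)$, which has valuation exactly $1$. The space is also zero for $n=2$, so $X^2+3X+3$ divides $F$. The quotient is thus a unit. For $n=3$ we evaluate at an element of valuation $1/6$, and obtain valuation $1/3$. ∎

## 5. Application to multiplicities

Let $J$ be the set of all positive integers if $p=3$, and the set of positive multiples of $p$ otherwise.

**Proposition 5.1.** *Fix $s\ge1$.*

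*(a) Let $\zeta$ have order $p^m$, let $j,j'\in J$ be distinct and less than $sN_m$, and put $\nu=v(j-j')$. Then*
$$
v\big(A_j(\zeta u^s)-A_{j'}(\zeta u^s)\big)=
\begin{cases}p^{\nu+1-m}&\text{if }\nu+1<m,\\ \nu+2-m&\text{if }\nu+1\ge m.\end{cases}
$$

*(b) The map $(\zeta,j)\mapsto A_j(\zeta u^s)$ is injective on the set of all such pairs, with $m\ge1$ varying.*

*Proof.* (a) If $\nu+1\ge m$, use Proposition 3.5 with $v(K)=\nu+1-m$. Otherwise, Propositions 3.6 and 4.1 and Lemma 3.4(i) give the valuation $e_{\nu+1}/e_m$.

(b) Let $c_0$ be the constant term of $A_0$. By (4) and Lemma 3.4(i), $A_j(\zeta u^s)-c_0$ has valuation $1/e_m$. So the value determines $m$.

Suppose that $A_j(\zeta u^s)=A_{j'}(\zeta'u^s)$. Lemma 3.4(ii), applied to $A_{j'}$, gives
$$
v\big(A_j(\zeta u^s)-A_{j'}(\zeta u^s)\big)=v(\zeta-\zeta').
$$
If $j\ne j'$, the left side lies in $\mathbb Z[1/p]$ by (a). The right side is infinite or of the form $1/((p-1)p^b)$, so it does not. Hence $j=j'$, and then $\zeta=\zeta'$. ∎

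We record the effect of twisting. Let $k=s+1$ be even and $j>0$. The character $\chi$ of $f=f(\zeta,s,j)$ is even, so $\chi=\psi^{-2}$ for some $\psi$ modulo $p^{m+1}$. The twist $f\otimes\psi$ has trivial character and level dividing $Mp^{2m+2}$. Since $t\equiv2j+1-s$, we have
$$
a_\ell(f\otimes\psi)^2=\chi(\ell)^{-1}a_\ell(f)^2=\omega(\ell)^{-1}\ell^{\,s}\,A_j(\zeta u^s)^2.\tag{6}
$$

### 5.1. The case $p=3$

*Proof of Theorem 1.1.* Put $x=\chi(u)u^{k-1}$. By section 4, the forms $f_j=f(\chi(u),k-1,j)$ are a basis of newforms, and
$$
a_\ell(f_j)=(-1)^jx^{\lambda/2}A_j(x).
$$
The valuation formula is Proposition 5.1(a). It shows that $a_\ell(f_j)\ne a_\ell(f_{j'})$ when $j\neq j'$ have the same parity.

For opposite parities we need $A_j(x)+A_{j'}(x)\ne0$. The series $\bar A_0$ has order $1$, so by (4) the same is true of $\bar A_j+\bar A_{j'}$. The sum therefore has valuation $1/e_m$. ∎

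*Proof of Theorem 1.2.* Let $g$ be one of these newforms. Its local component is induced from characters $\mu,\mu^{-1}$ of conductor $3^{m+1}\ge9$. A twist makes one of them unramified, and leaves the other of conductor $3^{m+1}$. So $g$ is the newform attached to $f(\zeta,s,j)\otimes\psi$, as in (6). Conversely, every such twist belongs to our set, which is therefore stable under Galois conjugation. By (6), $a_\ell(g)$ has valuation $1/e_m$.

Suppose that $a_\ell(g)=a_\ell(g')$, where $g'$ comes from $(\zeta',j')$. Then (6) gives $A_j(\zeta u^s)=\pm A_{j'}(\zeta'u^s)$. Replacing $f(\zeta',s,j')$ by its twin changes this sign, by (2) and (5), and does not change its class up to twist. So we may take the sign to be $+$, and Proposition 5.1(b) gives $(\zeta,j)=(\zeta',j')$.

Thus $g'$ is a twist of $g$ by a character of $3$-power conductor with trivial square, that is, $g'=g$ or $g'=g\otimes\omega$. The second is impossible, because $a_\ell(g\otimes\omega)=-a_\ell(g)\ne a_\ell(g)$.

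It follows that an automorphism of $\overline{\mathbb Q}$ fixing $a_\ell(g)$ fixes $g$. So $a_\ell(g)$ generates the coefficient field $E$, which is totally real.

For $k=2$, the Frobenius polynomial at $\ell$ of the attached abelian variety is the norm from $E$ of $X^2-a_\ell X+\ell$. We have $a_\ell^2\ne4\ell$ because $v(a_\ell)>0$. By the Weil bound, a root is then non-real and generates a quadratic extension of $E$. The Frobenius polynomial is thus irreducible, and the reduction is simple. ∎

### 5.2. The case of any odd prime

*Proof of Theorem 1.3.* We may assume $V\ne0$. Put $s=k-1$, so that $\dim V=O(sp^r)$. Implied constants depend only on $p$, and $r$ is large.

Let $V=S_k(p^r,\chi)$. Put $m=r-1$ and $\zeta=\chi(u)$, and let $t$ be the tame exponent of $\chi$. Since $t\equiv k\pmod 2$, we can choose $j_0$ with $2j_0+1-s\equiv t\pmod{p-1}$. There are $\gg sp^r$ integers $0<j<sN_m$ with $p\mid j$ and $j\equiv j_0\pmod{p-1}$. The corresponding forms $f(\zeta,s,j)$ lie in $V$. Their eigenvalues are the numbers $A_j(\zeta u^s)$ times a common nonzero factor, so they are distinct by Proposition 5.1.

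Let $V=S_k(\Gamma_0(p^r))$, and put $m=\lfloor r/2\rfloor-1$. There are $\gg e_m\cdot sN_m\gg sp^r$ pairs $(\zeta,j)$ with $\zeta$ of order $p^m$, $j\in J$ and $j<sN_m$. Each gives an eigenform $f\otimes\psi$ in $V$. By (6) and Proposition 5.1(b), at most two pairs give the same eigenvalue. ∎

## 6. Application to Ramanujan graphs

Let $\mathcal O$ be the Hurwitz order, and fix an isomorphism $\mathcal O\otimes\mathbb Z_7\cong M_2(\mathbb Z_7)$. The graph $G_r$ joins each point of $\mathbb P^1(\mathbb Z/7^r)$ to its images under the six quaternions of Theorem 1.4. It has $8\cdot7^{r-1}$ vertices, and it is a Ramanujan graph of Lubotzky–Phillips–Sarnak type [LPS].

*Proof of Theorem 1.4.* The order $\mathcal O$ has class number one, and the six quaternions represent its elements of norm $5$ modulo units. So the $\mathcal O^\times$-invariant functions on $G_r$ are the quaternionic forms of discriminant $2$ and level $7^r$, and the adjacency operator acts on them as $T_5$. By Jacquet–Langlands [JL], $a_5(g)$ is an eigenvalue of $G_r$ for every newform $g$ of weight $2$, trivial character and level $2\cdot7^{r'}$ with $r'\le r$.

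We work in the cuspidal case, with $s=1$, $r$ large and $m=\lfloor r/2\rfloor-1$. The forms $f(\zeta,1,j)$ are new at $2$: otherwise their eigensystems would occur twice in tame level $2$, contradicting Lemma 3.2. Their twists therefore give eigenvalues of $G_r$. As in section 5.2, there are $\gg7^r$ pairs $(\zeta,j)$, and at most two of them give the same eigenvalue. Decreasing $c$ covers the remaining small values of $r$. ∎

## 7. Concluding comments

For the operator $U_p$ at the prime dividing the level, distinctness of eigenvalues follows from distinctness of slopes, which was proved for $p=2$ in [BK] and for $p=3$ in [Ro]. In Theorem 1.1 all eigenvalues of $T_\ell$ have the same valuation $1/e_m$, so its Newton polygon does not separate any two of them.

Our results do not settle the multiplicity problem for general levels. The forms we use are principal series at $p$, so we say nothing about supercuspidal forms or about squarefree levels. For $p\ge5$ we control a positive proportion of the eigenvalues, not all of them. For $p=2$ the factor $2\gamma$ in Proposition 3.5 is not a unit, and the argument fails.

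Finally, Theorem 1.1 says that the characteristic polynomial of $T_\ell$ is squarefree. Its irreducible factors over $\mathbb Q(\chi)$ therefore correspond exactly to the Galois orbits of newforms. We do not know whether there is only one.
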